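# A closed dimension formula for asymptotic Hecke categories, unitarity, and two-sided cells

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elias, Rogel and Tubbenhauer compute categorical dimensions in asymptotic Hecke categories by a recursion that needs several hypotheses on the cell. We give a closed formula for every diagonal cell of every Coxeter group of finite rank. We prove that these categories are unitary, which settles the three cells of $H_4$ that they left open. The same method shows that in an irreducible Coxeter group that is neither finite nor affine, the two-sided cells are the fibres of Lusztig's $a$-function. We also extend their closed formula for local intersection forms from weak-order covers to all Bruhat covers.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite. Let $V$ be a real vector space of minimal dimension with a nondegenerate symmetric form and linearly independent vectors $\alpha_s$ satisfying $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. This is the realization of [EW14, EW21, Wi], identified with its dual.

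Put $R=\operatorname{Sym}V$, with $R_k=\operatorname{Sym}^kV$ in degree $2k$. The form makes elements of $R$ into functions on $V$. Fix any dominant regular $\rho\in V$, so that $(\rho,\alpha_s)>0$ for all $s$. With $P_{y,x}$ the Kazhdan–Lusztig polynomials, define
$$T_x=\sum_{y\le x}(-1)^{\ell(y)}P_{y,x}(1)\,y\in\mathbb Z[W],$$
$$F_k(x)=(T_x\rho^k)(\rho)=\sum_{y\le x}(-1)^{\ell(y)}P_{y,x}(1)\,(y\rho,\rho)^k .$$

A *diagonal cell* $H$ is the intersection of a left cell with its inverse. It contains one Duflo involution $d$. Lusztig's asymptotic Hecke category $\mathbf A_H$ has simple objects $A_x$ for $x\in H$, and unit $A_d$.

### Previous results

The categories $\mathbf A_H$ are rigid and pivotal [EW21]. They were identified for finite Weyl groups in [BFO, Os14]. Dihedral groups and some cells of $H_3$ and $H_4$ are treated in [RT, Ro].

The paper [ERT] expresses $\dim A_x$ as a ratio of two diagrams and evaluates it under three hypotheses:

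- If $x$ lies above $d$ in the weak right order, the ratio reduces to a partial trace.
- If $d$ is the longest element of a parabolic subgroup, the remaining functional is a Demazure operator.
- If the branching graph from $d$ to $x$ is linear, the partial trace satisfies a recursion.

That paper announces computer calculations in type $H_4$. They give the dimensions in the middle cell and identify the categories in all but three of the other two-sided cells. It also gives a closed formula for the local intersection form $\operatorname{LIF}(x,s,y)$ when $x$ covers $y$ in the weak right order.

For finite Weyl groups, the action of $T_x$ on polynomials belongs to Joseph's theory of Goldie rank polynomials [Jo], and Theorem A(1) below is classical in that case. That theory, and Lusztig's positivity property of special representations [Lu18], motivated our approach.

The number of two-sided cells is known to be finite for affine Weyl groups [Lu, Theorem 18.2]. It is also known to be finite in families whose cells have been described explicitly, such as complete Coxeter graphs [Xie] and rank three [GX]. I know of no earlier proof in general. Chen and Hu [CH] proved that the $a$-function is always bounded.

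### New results

**Theorem A.** *Let $x\in W$ and $a=a(x)$.*

1. *$T_x$ is zero on $R_k$ for $k<a$ and has rank one on $R_a$. Moreover $F_a(x)\neq0$. Thus $a(x)=\min\{k:F_k(x)\ne0\}$.*
2. *If $x$ lies in a diagonal cell with Duflo involution $d$, then $T_x=\dim(A_x)\,T_d$ on $R_a$. In particular,*
$$\boxed{\ \dim A_x=\frac{\sum_{y}(-1)^{\ell(y)}P_{y,x}(1)\,(y\rho,\rho)^{a}}{\sum_{y}(-1)^{\ell(y)}P_{y,d}(1)\,(y\rho,\rho)^{a}}\ }$$

This removes all three hypotheses, and no idempotents have to be computed.

**Theorem B.** *For every diagonal cell $H$, the complexification of $\mathbf A_H$ is a rigid $C^*$-tensor category. The positive intrinsic dimension of $A_x$ is $(-1)^{\ell(x)-a(x)}\dim A_x$. If $H$ is finite, then*
$$\dim A_x=(-1)^{\ell(x)-a(x)}\operatorname{FPdim}A_x .$$

Corollary 5.2 uses this to identify the three remaining categories in type $H_4$.

**Theorem C.** *If $W$ is irreducible and neither finite nor affine, then*
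$$x\le_{LR}y\iff a(x)\ge a(y).$$
*Hence the two-sided cells are the fibres of $a$, and they are totally ordered. Combined with [CH], this shows that every Coxeter group of finite rank has finitely many two-sided cells.*

Write $t_\beta$ for the reflection in a positive root $\beta$.

**Theorem D.** *Let $x$ cover $y$ in the Bruhat order, and let $s\in S$ satisfy $ys<y$ and $xs>x$. Put $z=ys$ and write the Bruhat interval $[z,x]$ as $\{z,y,y',x\}$. Define positive roots by $x=yt_\beta$ and $y'=zt_\gamma$. Then $\operatorname{LIF}(x,s,y)$ is the unique real number $L$ such that*
$$s(\beta)+L\alpha_s\in\mathbb R\gamma .$$

We do not treat local intersection forms with $\ell(x)-\ell(y)\ge3$.

The boundedness theorem of [CH] is used in two places. One is the last sentence of Theorem C. The other is, as in [ERT], the standard cell theory needed to define $\mathbf A_H$ outside the finite and affine cases.

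## 2. Background

We work with Soergel bimodules and write tensor products by juxtaposition. Let $\operatorname{Hom}^k$ denote maps of degree $k$. For $f\in R$, let $\varphi\cdot f$ be the map $\varphi$ followed by right multiplication by $f$. Let $M_f$ be multiplication by $f$ in the middle of a product $BB'$.

We have $x\le_{LR}y$ if a shift of $B_x$ is a summand of some $BB_yB'$. The number $a(z)$ is the supremum of the $k$ for which $B_z(k)$ is a summand of some $B_xB_y$. The multiplicities in $B_xB_y$ are symmetric under $k\mapsto-k$.

By [EW14] and Soergel's Hom formula,
$$\operatorname{Hom}^{k}(B_x,B_y)=0\quad(k<0),\qquad \operatorname{Hom}^0(B_x,B_y)=\delta_{xy}\,\mathbb R. \tag{2.1}$$

### Flips, cups and traces

Soergel diagrams are invariant under isotopy [EW16]. Let $\dagger$ be the vertical flip. It preserves degrees and tensor products, and it reverses composition. It is the adjoint for the intersection forms, as one checks on generators.

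The intersection form on a reduced Bott–Samelson bimodule is nondegenerate on a top summand [EW21, §2.3]. We may therefore realize $B_x$ as the image of a self-adjoint top idempotent. Rotating this idempotent gives a model of $B_{x^{-1}}$.

Different models are identified by the canonical isomorphisms of [ERT, §§3.8–3.9]. These preserve the 1-tensor and are induced by rex moves. Flips, rotations and composites of canonical isomorphisms are therefore canonical. We obtain degree zero maps
$$\mathrm{cup}_x:R\to B_xB_{x^{-1}},\qquad \mathrm{cap}_x=\mathrm{cup}_x^\dagger,$$
which satisfy
$$(\mathrm{cap}_x\otimes1)(1\otimes\mathrm{cup}_{x^{-1}})=\mathrm{id}_{B_x}=(1\otimes\mathrm{cap}_{x^{-1}})(\mathrm{cup}_x\otimes1). \tag{2.2}$$

Closing an endomorphism on the right gives its trace $\operatorname{Tr}(\varphi)\in R$. On $B_x$ this is $\mathrm{cap}_x(\varphi\otimes1)\mathrm{cup}_x$. We have $\operatorname{Tr}(\varphi\psi)=\operatorname{Tr}(\psi\varphi)$.

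For $\varphi\in\operatorname{End}(BB')$, closing only $B'$ gives $\operatorname{ptr}(\varphi)\in\operatorname{End}(B)$. It has the same degree and the same trace as $\varphi$.

### Relative Hodge theory

Let $H_z^k(B)$ be the multiplicity space of $B_z(-k)$ in $B$. Explicitly, it is $\operatorname{Hom}^k(B_z,B)$ modulo the maps $g$ such that $\pi g=0$ for all $\pi\in\operatorname{Hom}^{-k}(B,B_z)$. We use two consequences of [EW21, Theorem 3.3].

**(HL)** For $k\ge0$, the map $M_{\rho^k}:H^{-k}_z(B_xB_y)\to H^k_z(B_xB_y)$ is bijective.

**(HR)** Suppose $H^j_z(B_xB_y)=0$ for all $j<-k$. Then the form $(g,h)\mapsto g^\dagger M_{\rho^k}h$ on $H^{-k}_z(B_xB_y)$ is definite, with sign
$$(-1)^{(\ell(x)+\ell(y)-\ell(z)-k)/2}.$$
The exponent is an integer whenever the space is nonzero.

### Local Hodge theory

Let $K=\operatorname{Hom}^\bullet(R,B_w)$, the largest submodule of $B_w$ on which the two $R$-actions agree. Let $N$ be the largest such quotient. Both are free over $R$.

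Specialize along $R\to\mathbb R[\xi]$, $v\mapsto(v,\rho)\xi$. The local hard Lefschetz theorem [Wi, Theorem 1.1] says that the natural map $K_\rho\to N_\rho$ is injective, and that on its cokernel $C$,
$$\xi^j:C^{-j-1}\to C^{j-1}\quad\text{is bijective for all }j\ge0. \tag{2.3}$$

**Lemma 2.1.** *Suppose the lowest nonzero graded piece of $\operatorname{Hom}^\bullet(R,B_w)$ is a line $\mathbb R\eta$. Then the polynomial $\eta^\dagger\eta\in R$ does not vanish at $\rho$.*

*Proof.* Let $\delta=\deg\eta$. The flip identifies $K$ with $\operatorname{Hom}^\bullet(B_w,R)$, which is the dual of $N$. So $N$ has a homogeneous basis $n_1,n_2,\dots$ with $\deg n_1=-\delta$ and $\deg n_i<-\delta$ for $i>1$. The map $\eta^\dagger$ sends $n_1$ to a nonzero scalar and kills the other $n_i$.

Suppose $(\eta^\dagger\eta)(\rho)=0$. Then the image of $\eta$ in $N_\rho$ has no $n_1$-component. It has degree $\delta$, so it equals $\xi^{\delta+1}n$ for some $n$ of degree $-\delta-2$. By (2.3) with $j=\delta+1$, the element $n$ lies in $K_\rho$. By (2.1), $K_\rho$ vanishes in negative degrees, so $n=0$.

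But $\eta$ is part of a basis of $K$, so this contradicts the injectivity of $K_\rho\to N_\rho$. ∎

## 3. Traces and the $a$-function

We compute the trace of right multiplication on $B_x$ in two ways.

**Lemma 3.1.** *For $f\in R$ we have $\operatorname{Tr}(\mathrm{id}_{B_x}\cdot f)=T_xf$.*

*Proof.* Put $\tau_B(f)=\operatorname{Tr}(\mathrm{id}_B\cdot f)$. By cyclicity, $\tau_B$ depends only on the isomorphism class of $B$ and is additive in $B$. It is unchanged by shifts. Closing one factor at a time gives $\tau_{BB'}=\tau_B\tau_{B'}$.

So $[B]\mapsto\tau_B$ is a representation of the Hecke algebra specialized at $v=1$, which is $\mathbb Z[W]$. An $s$-coloured circle containing $f$ equals $\alpha_s\partial_sf=f-sf$. Hence $[B_s]=1+s$ is sent to $1-s$, and each $y\in W$ is sent to $(-1)^{\ell(y)}y$. Finally, $[B_x]=\sum_yP_{y,x}(1)y$ at $v=1$. ∎

By adjunction and (2.1), the space $\operatorname{Hom}^\bullet(R,B_xB_{x^{-1}})$ vanishes in negative degrees. In degree zero it is spanned by $\mathrm{cup}_x$.

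Decompose $B_xB_{x^{-1}}$ into indecomposables. Exactly one summand receives a nonzero degree zero map from $R$. Call it $B_d(\delta)$, where $d=d(x)$ and $\delta=\delta(x)$. It follows that:

- The lowest nonzero piece of $\operatorname{Hom}^\bullet(R,B_d)$ is a line $\mathbb R\eta$ in degree $\delta\ge0$.
- No other summand has the form $B_d(k)$ with $k\ge\delta$.

Let $\iota_x\in\operatorname{Hom}^{-\delta}(B_d,B_xB_{x^{-1}})$ be the inclusion of this summand, scaled so that
$$\mathrm{cup}_x=\iota_x\eta. \tag{3.1}$$
Define
$$p_x=\eta^\dagger\eta\in R_\delta,\qquad \mu_x(f)=\iota_x^\dagger M_f\iota_x\in\mathbb R\quad(f\in R_\delta).$$

**Proposition 3.2.** *Every endomorphism of $B_x$ of degree less than $2\delta$ has trace zero. Moreover,*
$$T_xf=\mu_x(f)\,p_x\quad(f\in R_\delta),\qquad \mu_x(\rho^\delta)\ne0,\qquad p_x(\rho)\ne0 .$$

*Proof.* By (3.1),
$$\operatorname{Tr}(\varphi)=\eta^\dagger\,[\iota_x^\dagger(\varphi\otimes1)\iota_x]\,\eta .$$
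The bracket is an endomorphism of $B_d$ of degree $\deg\varphi-2\delta$. So (2.1) gives the first claim. Taking $\varphi=\mathrm{id}\cdot f$ and using Lemma 3.1 gives the formula for $T_xf$.

The map $\iota_x$ spans the lowest nonzero multiplicity space $H_d^{-\delta}(B_xB_{x^{-1}})$, so $\mu_x(\rho^\delta)\neq0$ by (HR). Lemma 2.1 gives $p_x(\rho)\ne0$. ∎

Thus $\delta(x)$ is the least $k$ with $F_k(x)\neq0$. Since $P_{y,x}=P_{y^{-1},x^{-1}}$ and $(y\rho,\rho)=(y^{-1}\rho,\rho)$, we get
$$F_k(x)=F_k(x^{-1}),\qquad \delta(x)=\delta(x^{-1}). \tag{3.2}$$

**Proposition 3.3.** *We have $\delta(x)=a(x)$, and $d(x)$ lies in the right cell of $x$. If $z\le_{LR}x$, then $a(z)\ge a(x)$.*

*Proof.* Define a map of degree $-\delta(x)$ by
$$m_x=(1\otimes\mathrm{cap}_{x^{-1}})(\iota_x\otimes1):B_dB_x\to B_x .$$
By (2.2) and (3.1),
$$m_x(\eta\otimes1)=\mathrm{id}_{B_x}. \tag{3.3}$$
So $B_x(-\delta(x))$ is a summand of $B_dB_x$, which gives $a(x)\ge\delta(x)$. A shift of $B_d$ is also a summand of $B_xB_{x^{-1}}$, so $d\sim_Rx$.

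For the reverse inequality, let $B_z(k)$ be a summand of some $B_xB_y$, with $k\ge0$. By (HL) there are maps $i:B_z\to B_xB_y$ and $\pi:B_xB_y\to B_z$, both of degree $-k$, with $\pi M_{\rho^k}i=\mathrm{id}$. Put $g=\rho^{\delta(z)}$. By Proposition 3.2 and cyclicity,
$$0\ne T_zg=\operatorname{Tr}(M_{\rho^k}\,i\pi\cdot g)=\operatorname{Tr}\big(\operatorname{ptr}(i\pi\cdot g)\cdot\rho^k\big).$$
Hence $\operatorname{ptr}(i\pi\cdot g)$ is a nonzero endomorphism of $B_x$. Its degree is $2\delta(z)-2k$, so (2.1) gives $k\le\delta(z)$. Thus $a=\delta$.

Finally, let a shift of $B_z$ be the image of an idempotent $e$ on $B_xB_s$. For $f\in R_k$, the polynomial $T_zf$ is the trace of $\operatorname{ptr}(e\cdot f)\in\operatorname{End}^{2k}(B_x)$. This vanishes if $k<\delta(x)$, so $\delta(z)\ge\delta(x)$. By (3.2), the same holds for summands of $B_sB_x$. These two relations generate $\le_{LR}$. ∎

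Propositions 3.2 and 3.3 prove Theorem A(1).

## 4. The dimension formula

Fix a diagonal cell $H$ in a two-sided cell $J$, with Duflo involution $d$ and $a$-value $a$. In §§4–5 we work modulo the monoidal ideal of maps that factor through cells strictly below $J$. The flip descends to this quotient, and (2.1) remains true there for $x,y\in J$.

### The category

For $z,x_1,\dots,x_n\in H$, put
$$E(z;x_1,\dots,x_n)=\operatorname{Hom}^{-(n-1)a}(B_z,B_{x_1}\cdots B_{x_n}).$$
We use the following standard facts; see [Lu, Chapters 14, 15, 18] and [ERT, §§5.2–5.3].

For $x,y\in H$, the product $B_xB_y$ is a sum of objects $B_u(k)$ with $u\in J$ and $k\le a$. Those with $k=a$ have $u\in H$. Thus $E(z;x,y)=H_z^{-a}(B_xB_y)$. The spaces $E(z;d,x)$ and $E(z;x,d)$ have dimension $\delta_{xz}$, and $E(d;x,x^{-1})$ is a line.

Decomposing two adjacent factors shows that composition gives isomorphisms
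$$\bigoplus_{u\in H}E(u;x,y)\otimes E(w;u,z)\ \xrightarrow{\sim}\ E(w;x,y,z)\ \xleftarrow{\sim}\ \bigoplus_{u\in H}E(u;y,z)\otimes E(w;x,u). \tag{4.1}$$
The category $\mathbf A_H$ is semisimple, with $\operatorname{Hom}(A_z,A_x\star A_y)=E(z;x,y)$ and with associator (4.1).

For $P,Q\in R_a$, let $M_{P,Q}$ insert $P$ and $Q$ in the two gaps of a triple product. Suppose $g=(g_1\otimes1)g_2$ and $h=(h_1\otimes1)h_2$ come from the summands $u$ and $u'$ on the left of (4.1). The map $g_1^\dagger M_Ph_1$ has degree zero, so (2.1) gives
$$g^\dagger M_{P,Q}h=\delta_{uu'}\,(g_1^\dagger M_Ph_1)(g_2^\dagger M_Qh_2). \tag{4.2}$$
Similarly, for $g=(1\otimes g_1)g_2$ and $h=(1\otimes h_1)h_2$ on the right of (4.1),
$$g^\dagger M_{P,Q}h=\delta_{uu'}\,(g_1^\dagger M_Qh_1)(g_2^\dagger M_Ph_2). \tag{4.3}$$

### Unit maps

Let $x\in H$. The element $d(x)$ lies in the right cell of $x$, and $\operatorname{Hom}^\bullet(R,B_{d(x)})$ starts in degree $a$. So $d(x)$ is the Duflo involution $d$. We use one map $\eta:R\to B_d$ for all $x\in H$, and put $\epsilon=\eta^\dagger$ and $p=\epsilon\eta$.

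Define
$$l_x=m_x^\dagger\in E(x;d,x),\qquad r_x=\big((\mathrm{cap}_x\otimes1)(1\otimes\iota_{x^{-1}})\big)^\dagger\in E(x;x,d).$$
By (2.2) and (3.1),
$$(\epsilon\otimes1)l_x=\mathrm{id}=(1\otimes\epsilon)r_x. \tag{4.4}$$
In particular, $l_x$ and $r_x$ span these two lines.

**Lemma 4.1.** *For every $g\in E(z;x,y)$,*
$$(r_x\otimes1)g=(1\otimes l_y)g. \tag{4.5}$$
*There is a linear form $\lambda$ on $R_a$, with $\lambda(\rho^a)\ne0$, such that*
$$l_x^\dagger M_Pl_x=r_x^\dagger M_Pr_x=\lambda(P)\qquad(x\in H,\ P\in R_a).$$
*For every $g\in E(z;x,y)$, the form $P\mapsto g^\dagger M_Pg$ is a multiple of $\lambda$.*

*Proof.* By (4.1), the map $g\mapsto(r_x\otimes1)g$ is an isomorphism $E(z;x,y)\to E(z;x,d,y)$. By (4.4), its inverse is composition with $1\otimes\epsilon\otimes1$. That inverse also sends $(1\otimes l_y)g$ to $g$. This proves (4.5).

Write $\lambda'_x(P)=r_x^\dagger M_Pr_x$ and $\lambda_y(P)=l_y^\dagger M_Pl_y$. For $g\ne0$, write $\nu(P)=g^\dagger M_Pg$. All three forms are nonzero at $\rho^a$ by (HR). Applying (4.2) and (4.3) to the two sides of (4.5) gives
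$$\lambda'_x(P)\,\nu(Q)=\nu(P)\,\lambda_y(Q).$$
Setting $P$ or $Q$ equal to $\rho^a$ shows that the three forms are proportional. Setting both equal to $\rho^a$ then gives $\lambda'_x=\lambda_y$.

A nonzero $g$ exists for each of the pairs $(x,d)$, $(d,d)$ and $(d,y)$. Therefore $\lambda'_x=\lambda_d=\lambda'_d=\lambda_y$ for all $x,y\in H$. ∎

### Proof of Theorem A(2)

Let $lu_x=(1\otimes m_x)(\mathrm{cup}_d\otimes1)\in E(x;d,x)$ be the rotation of $\iota_x$. The dimension in [ERT, §5.5] is the ratio
$$\dim A_x=\frac{\iota_x^\dagger M_{\rho^a}\iota_x}{lu_x^\dagger\, M_{\rho^a}\,lu_x}. \tag{4.6}$$
The auxiliary signs used there cancel in this ratio. That paper defers to a sequel the proof that (4.6) is independent of $\rho$ and is a categorical dimension. We use neither fact. The first follows from this proof, and §5 gives a spherical structure with these dimensions.

Before passing to the quotient, we have $(\epsilon\otimes1)\iota_d=\kappa\,\mathrm{id}_{B_d}$ for a scalar $\kappa$. Hence $(\epsilon\otimes1)\mathrm{cup}_d=\kappa\eta$. Composing this map with its flip gives
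$$\kappa^2p=\operatorname{Tr}(\eta\epsilon)=\epsilon\eta=p .$$
Since $p\ne0$, we get $\kappa=\pm1$.

By (3.3), $(\epsilon\otimes1)lu_x=\kappa\,\mathrm{id}$. Comparing with (4.4) gives $lu_x=\kappa l_x$ and $\iota_d=\kappa l_d$. So the denominator of (4.6) is $\lambda(\rho^a)$, and $\mu_d=\lambda$.

Lemma 4.1 with $g=\iota_x$ now gives $\mu_x=\dim(A_x)\,\lambda$. By Proposition 3.2, for all $f\in R_a$,
$$T_xf=\dim(A_x)\,\lambda(f)\,p=\dim(A_x)\,T_df .$$
Take $f=\rho^a$, evaluate at $\rho$, and divide by $F_a(d)\ne0$. ∎

**Example.** Let $m_{st}\ge4$, $c=2\cos(\pi/m_{st})$ and $(\rho,\alpha_s)=(\rho,\alpha_t)=1$. Then $T_s\rho=\alpha_s$ and
$$T_{sts}\rho=(1-s-t+st+ts-sts)\rho=(c^2-1)\alpha_s.$$
So $\dim A_{sts}=c^2-1$, the quantum integer $[3]$.

## 5. Unitarity

### Proof of Theorem B

Define forms on $E(z;x,y)$ and on $E(w;x,y,z)$, respectively, by
$$\langle g,h\rangle=(-1)^{(\ell(x)+\ell(y)-\ell(z)-a)/2}\,g^\dagger M_{\rho^a}h,$$
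$$\langle g,h\rangle=(-1)^{(\ell(x)+\ell(y)+\ell(z)-\ell(w)-2a)/2}\,g^\dagger M_{\rho^a,\rho^a}h.$$
The first is positive definite by (HR).

In a summand of (4.1), the two signs multiply to the sign on the triple space, because $\ell(u)$ cancels. So (4.2) and (4.3) say that both maps in (4.1) are isometries. The associator is therefore orthogonal.

Rescale $\eta$ so that $|\lambda(\rho^a)|=1$. Then all $l_x$ and $r_x$ are unit vectors, and (4.5) is the triangle axiom for them. A semisimple monoidal category with Hilbert multiplicity spaces, a unitary associator and unitary unitors is a $C^*$-tensor category. This applies to $\mathbf A_H\otimes\mathbb C$, which is rigid by [EW21, §5].

The vectors $\iota_x$ and $\iota_{x^{-1}}$ are nonzero maps from the unit to $A_x\star A_{x^{-1}}$ and to $A_{x^{-1}}\star A_x$. Their zigzag is the scalar
$$\zeta=\big\langle(\iota_x\otimes1)l_x,\ (1\otimes\iota_{x^{-1}})r_x\big\rangle .$$
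The intrinsic dimension of $A_x$ in the sense of [LR] is $\|\iota_x\|\,\|\iota_{x^{-1}}\|/|\zeta|$.

To compute $\zeta$, slide the first copy of $\rho^a$ down and the second up. This gives $\zeta=(-1)^{\ell(x)-a}\,l_x^\dagger M_{\rho^a}\psi$, where
$$\psi=(\iota_x^\dagger\otimes1)(1\otimes\iota_{x^{-1}})M_{\rho^a}r_x\in E(x;d,x).$$
Since $\epsilon\iota_x^\dagger=\mathrm{cap}_x$, we have
$$(\epsilon\otimes1)\psi=r_x^\dagger M_{\rho^a}r_x=\lambda(\rho^a).$$
By (4.4), $\psi=\lambda(\rho^a)l_x$. Therefore
$$\zeta=(-1)^{\ell(x)-a}\lambda(\rho^a)^2=(-1)^{\ell(x)-a}. \tag{5.1}$$

Next, $\|\iota_x\|^2=|\mu_x(\rho^a)|=|\dim A_x|$. Theorem A and (3.2) give $\dim A_{x^{-1}}=\dim A_x$. So the intrinsic dimension of $A_x$ is $|\dim A_x|$.

By (HR), the numerator and denominator of (4.6) have signs $(-1)^{(2\ell(x)-\ell(d)-a)/2}$ and $(-1)^{(\ell(d)-a)/2}$. Hence $\dim A_x$ has sign $(-1)^{\ell(x)-a}$.

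The intrinsic dimension is a positive character of the Grothendieck ring [LR]. When $H$ is finite, the only such character is $\operatorname{FPdim}$. ∎

The parity of $\ell(x)-a$ is a $\mathbb Z/2$-grading of $\mathbf A_H$. Twisting the canonical unitary spherical structure by this grading gives a spherical structure whose dimensions are exactly (4.6).

### Cells with two elements

**Corollary 5.1.** *Let $H=\{d,x\}$ have two elements. Over $\mathbb C$, one of the following holds.*

1. *$A_x\star A_x\cong A_d\oplus A_x$. Then $\mathbf A_H$ is the unitary Fibonacci category, and $\dim A_x=(1+\sqrt5)/2$.*
2. *$A_x\star A_x\cong A_d$. Then $\mathbf A_H\simeq\mathrm{Vec}^\omega_{\mathbb Z/2}$, and $\omega$ is nontrivial exactly when $\ell(x)-\ell(d)$ is odd.*

*Proof.* By [Os03] there are four fusion categories of rank two: Fibonacci, Yang–Lee, and $\mathrm{Vec}^\omega_{\mathbb Z/2}$ for the two classes $\omega$. The Yang–Lee category is not unitary, so Theorem B excludes it. In case 1, the grading forces $\ell(x)-a$ to be even, so the dimension is positive.

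In case 2, $\iota_x$ is a unitary isomorphism $A_d\to A_x\star A_x$. Its zigzag $\zeta$ is then the value $\omega(x,x,x)$ of the normalized cocycle. Apply (5.1) and $\ell(d)\equiv a\pmod2$. ∎

In type $H_4$, the two-sided cells below the middle cell have $a$-values $15,16,18,22,31,60$. Their diagonal cells are singletons except for $a=18,22,31$, where they have two elements. These three cells are the $w_0$-duals of the cells with $a=3,2,1$. For $a=1,2,22,31$ the fusion rule is that of case 1. For these data see [Al] and [MMMTZ].

**Corollary 5.2.** *In type $H_4$, the category $\mathbf A_H$ is the unitary Fibonacci category for $a=22$ and $a=31$. For $a=18$ it is $\mathrm{Vec}^\omega_{\mathbb Z/2}$ with $\omega$ nontrivial. In each case it is equivalent to the category of the $w_0$-dual cell.*

*Proof.* Corollary 5.1 handles $a=1,2,22,31$.

The cell with $a=3$ contains the diagonal cell $\{232,\,232123\}$, where $m_{12}=5$; see [ERT, §5.7]. Its two lengths have opposite parity. The same holds after multiplication by the central element $w_0$, which gives a diagonal cell with $a=18$. The grading rules out case 1, so both categories are $\mathrm{Vec}^\omega_{\mathbb Z/2}$ with $\omega$ nontrivial.

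Diagonal cells in one two-sided cell have equivalent Drinfeld centers [RT, §3], and the three categories in Corollary 5.1 have inequivalent centers. So the choice of diagonal cell does not matter. ∎

## 6. Two-sided cells: proof of Theorem C

Proposition 3.3 shows that $x\le_{LR}y$ implies $a(x)\ge a(y)$. We prove the converse for $W$ irreducible and neither finite nor affine.

**Step 1: a choice of $\rho$.** Let $U\subset V$ be the span of the simple roots, and let $\bar U$ be its quotient by the radical of the form.

The Gram matrix of the simple roots is $2I-G$, where $G$ is nonnegative and irreducible. It is not positive semidefinite. So $G$ has a positive eigenvector $(u_s)$ with eigenvalue greater than $2$. Then $\rho=-\sum_s u_s\alpha_s$ is dominant regular and lies in $U$. We use this $\rho$.

**Step 2: irreducibility.** The form on $\bar U$ is indefinite and $|S|\ge3$. A Lorentzian plane has no three vectors of positive norm with pairwise nonpositive products. Hence $\dim\bar U\ge3$.

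Benoist and de la Harpe [BH] proved that $W$ is Zariski dense in the group of isometries of $U$ that fix the radical pointwise; see also the statement in [Co]. So the image of $W$ is Zariski dense in $O(\bar U)$.

Put $\bar R=\operatorname{Sym}\bar U$. Let $q\in\bar R_2$ be the invariant quadric and $\Delta$ the invariant Laplacian. We use three classical facts, valid in dimension at least three:

- $\bar R_k=(\ker\Delta)_k\oplus q\bar R_{k-2}$.
- The ring $Q=\bar R/(q)$ is a domain.
- Each $Q_k$ is an irreducible $O(\bar U)$-module.

By density, each $Q_k$ is an irreducible $W$-module.

**Step 3: $p_x$ and $\mu_x$ survive in $Q$.** Let $a=a(x)$. The polynomial $p_x$ is a multiple of $T_x\rho^a$, so it lies in $\operatorname{Sym}^aU$. Evaluation at $\rho\in U$ factors through $\bar R$, and $p_x(\rho)\ne0$. So the image $\bar p_x\in\bar R$ is nonzero.

The operator $T_x$ acts on $\bar R$ and kills $\bar R_k$ for $k<a$. It commutes with $\Delta$ and with multiplication by $q$. It follows that $\Delta\bar p_x=0$. Thus *the image of $p_x$ in $Q_a$ is nonzero*.

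It also follows that $T_x$ kills $q\bar R_{a-2}$. For $f\in\operatorname{Sym}^aU$ we have $T_x\bar f=\mu_x(f)\bar p_x$. Thus *$\mu_x$ descends to a linear form on $Q_a$*. This form is nonzero, since $\mu_x(\rho^a)\ne0$.

**Step 4: conclusion.** Let $I_y\subset R=\operatorname{End}^\bullet(R)$ consist of the maps that factor through sums of shifts of objects $B_z$ with $z\le_{LR}y$. This is a homogeneous ideal. It contains $p_y$, because $d(y)\sim_Ry$. It is $W$-stable, because $f-sf=\mathrm{cap}_sM_f\,\mathrm{cup}_s$.

Suppose $a=a(x)\ge a(y)$. The image of $I_y\cap\operatorname{Sym}U$ in $Q$ is a $W$-stable homogeneous ideal. By Step 3 it meets $Q_{a(y)}$ nontrivially. Since $Q$ is a domain, it meets $Q_a$ nontrivially. By Step 2 it contains $Q_a$.

By Step 3 there is therefore an $f\in I_y\cap R_a$ with $\mu_x(f)=1$, that is,
$$\mathrm{id}_{B_{d(x)}}=\iota_x^\dagger M_f\iota_x .$$
The right side factors through $B_xBB_{x^{-1}}$, where every summand of $B$ is a shift of some $B_z$ with $z\le_{LR}y$. So $B_{d(x)}$ is a summand of this product. Hence $x\sim_Rd(x)\le_{LR}y$.

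**Finiteness.** Two-sided cells of a direct product are products of two-sided cells, so we may assume $W$ is irreducible. The finite case is trivial, and the affine case is [Lu, Theorem 18.2]. Otherwise the cells are the fibres of $a$, which is bounded by [CH]. ∎

## 7. Local intersection forms: proof of Theorem D

For a Bruhat cover $v<w$, let $u_{w,v}:B_w\to B_v$ be the unique degree one map that preserves the 1-tensor. It is given by a dot on the letter deleted from a reduced expression of $w$ [ERT, §4.2].

Let $Y:B_y\to B_yB_s$ be the trivalent vertex of [ERT, §4.1]. For $\theta\in\operatorname{End}^2(B_y)$, put $\Phi(\theta)=Y^\dagger(\theta\otimes1)Y\in\mathbb R$. By definition,
$$\operatorname{LIF}(x,s,y)=\Phi(\theta),\qquad\text{where }\theta=u_{x,y}u_{x,y}^\dagger .$$

By the expanded Hom formula [ERT, §2.5], we can write
$$\theta=\mathrm{id}\cdot f+k\,u_{y,z}^\dagger u_{y,z}+\theta'. \tag{7.1}$$
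Here $f\in V$ and $k\in\mathbb R$, and $\theta'$ is a sum of composites $B_y\to B_v\to B_y$ of degree one maps with $v<y$ and $v\ne z$. The computations in [ERT, §4.5] give
$$\Phi(\mathrm{id}\cdot f)=\partial_sf,\qquad\Phi(u_{y,z}^\dagger u_{y,z})=1,\qquad\Phi(\theta')=0.$$
Hence
$$\operatorname{LIF}(x,s,y)=\partial_sf+k. \tag{7.2}$$

We determine $f$ and $k$ by localization. Over the fraction field of $R$, the bimodule $B_w$ splits into components $B_w^v$ of dimension $P_{v,w}(1)$, and morphisms respect this splitting.

If $v\le w$ and $\ell(w)-\ell(v)\le2$, then $B^v_w$ is a line. It is spanned by the $v$-component of the 1-tensor, since dots carry that vector to the nonzero top component of the 1-tensor of $B_v$. In these bases, a morphism $\varphi$ acts on the $v$-components as right multiplication by a scalar $\varphi^v$. Each dot $u$ has scalar $1$.

For a cover $w=vt_\nu$, we claim that
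$$(u_{w,v}^\dagger)^v=\nu. \tag{7.3}$$
Write reduced products $w=w_1tw_2$ and $v=w_1w_2$ with $t\in S$. Exactly one subexpression of the word for $w$ expresses $v$. So the top idempotents act as the identity on the $v$-components of both Bott–Samelson bimodules. The two dots in $u_{w,v}u_{w,v}^\dagger$ compose to $\alpha_t$, placed between $w_1$ and $w_2$. On the $v$-component this is right multiplication by $w_2^{-1}\alpha_t=\nu$, which proves (7.3).

Taking $y$-components in (7.1) now gives $f=\beta$. The term $\theta'$ vanishes on $z$-components, because $z\le v<y$ forces $v=z$. So (7.2) and (7.3) give
$$\theta^z=\beta+k\alpha_s=s(\beta)+\operatorname{LIF}(x,s,y)\,\alpha_s. \tag{7.4}$$

Since dots have scalar $1$, we also have
$$\theta^z=(u_{x,y}^\dagger)^z=(u_{x,y'}u_{x,y}^\dagger)^z .$$
The last map lies in $\operatorname{Hom}^2(B_y,B_{y'})$. The elements $y$ and $y'$ are incomparable. By the expanded Hom formula, this space is therefore spanned by composites of degree one maps through objects $B_v$ with $v<y$ and $v<y'$.

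Only $v=z$ contributes to the $z$-component. That contribution is a real multiple of $(u_{y',z}^\dagger u_{y,z})^z$, which equals $\gamma$ by (7.3). Thus (7.4) lies in $\mathbb R\gamma$.

Finally, $y'\ne y$ implies that $\gamma$ is not proportional to $\alpha_s$. So $L$ is unique. ∎

**Examples.** In type $A_3$, take $x=2132$, $y=212$ and $s=s_1$. Then $\beta=\gamma=\alpha_2+\alpha_3$, so $L=-1$. This agrees with the separate hand computation in [ERT, §4.6].

In type $\widetilde A_2$, take $x=1231$, $y=121$ and $s=s_2$. Then $\beta=\gamma=\alpha_1+\alpha_3$, so $L=-2$. Neither triple is a weak-order cover.
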